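# Poisson nucleation and Hamilton–Jacobi growth for the infinite-volume kinetic Ising model with vanishing field, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Glauber dynamics for the Ising model on the whole of $\mathbb Z^d$, in any dimension $d\ge2$ and at any subcritical temperature, started from the minus configuration under a field $h\downarrow0$. We describe the decay of the metastable phase on its own time scale. Droplets of the plus phase appear as a Poisson process in space-time, then grow and merge according to a deterministic Hamilton–Jacobi equation. It follows that the decay is never exponential: its Avrami exponent is at least $d+1$. The main step is a local relaxation estimate, valid for every initial configuration, which uses neither contours nor strong spatial mixing.

*MSC 2020:* 82C20, 60K35, 35F21.

*Keywords:* metastability, Glauber dynamics, nucleation and growth, Avrami law, viscosity solutions.

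## 1 Model and results

### 1.1 The dynamics

We fix $d\ge2$ and $\beta>\beta_c(d)$, and we use the normalization of [SS, GMV]. For a finite $\Lambda\subset\mathbb Z^d$ and a boundary condition $\eta$, the Gibbs measure is
$$\mu_\Lambda^\eta(\sigma)\propto\exp\Big\{\frac\beta2\sum_{x\sim y}\sigma_x\sigma_y+\frac{\beta h}2\sum_{x\in\Lambda}\sigma_x\Big\},$$
where the first sum runs over the edges touching $\Lambda$ and $\sigma=\eta$ outside $\Lambda$. We write $\mu_\pm$ for the two pure phases at $h=0$ and $m^*$ for the spontaneous magnetization.

The flip rates are nearest-neighbour, translation invariant, attractive, reversible for these measures, and bounded above and below uniformly in $h$. The heat bath and Metropolis rates are examples. All processes are built from the same Poisson clocks and marks, so that the order between configurations is preserved. We denote by $X^{\eta,s}_t$ the process started from $\eta$ at time $s$. Our object of study is $X=X^{-,0}$.

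### 1.2 Metastability in infinite volume

Schonmann [Sch] showed that, at low temperature, the logarithm of the time needed by $X$ to leave the minus phase is of order $1/h^{d-1}$. For $d=2$ and all $\beta>\beta_c$, Schonmann and Shlosman [SS] found the constant. Bodineau, Graham and Wouts [BGW] extended the upper bound of [SS] to higher dimensions. For fixed $h$ and $\beta\to\infty$, the corresponding results are in [DS, CM]. These results are on the logarithmic scale and do not describe the transition itself.

Gaudillière, Milanesi and Vares [GMV] described the transition in a planar box with side of order $1/h$, where the transition time is asymptotically exponential. In Comment iv after their Theorem 1, they leave open the law of this time in infinite volume. There, nucleation and growth take times of the same exponential order, so logarithmic estimates cannot decide the question.

The physical theory goes back to Kolmogorov, Johnson, Mehl and Avrami; see [Avr], and [RTMS] for the Ising model. It postulates that droplets appear at a constant rate and that their boundaries move at a deterministic speed. We derive both postulates from the spin dynamics, in particular in dimension three.

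### 1.3 A space-time description

Let $v$ be a positive Lipschitz function on the unit sphere and set $H(q)=\|q\|_2\,v(q/\|q\|_2)$.

**Definition 1.1.** Let $\Pi\subset\mathbb R^d\times[0,\infty)$ be non-empty and locally finite. Its *arrival time* $\Theta$ is the largest viscosity subsolution of $H(\nabla\Theta)=1$ on $\mathbb R^d$ such that $\Theta(y)\le s$ for all $(y,s)\in\Pi$.

Thus $H(\nabla\phi(y))\le1$ whenever a smooth $\phi$ touches $\Theta$ from above at $y$, and $\Theta$ is $(1/\min v)$-Lipschitz. By Perron's method [CIL], $H(\nabla\phi(y))\ge1$ whenever $\phi$ touches $\Theta$ from below at $y$ and $(y,\Theta(y))\notin\Pi$. The set $\{\Theta\le t\}$ is born at the points of $\Pi$ and grows with normal velocity $v(n)$.

Given $v_h$ and a rate $J_h$, we define the growth shape and the Avrami time by
$$\mathcal K_h=\{y:\ y\cdot n\le v_h(n)\text{ for all }n\},\qquad J_h|\mathcal K_h|\,t_h^{d+1}=d+1 .$$

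**Theorem 1.** *For every $d\ge2$ and $\beta>\beta_c$ there are $c,C>0$ and, for small $h$, a rate $J_h$, a velocity $v_h$, a time $\ell_h\to\infty$ and a number $\gamma_h\to0$ with*
$$e^{-C/h^{d-1}}\le J_h\le e^{-c/h^{d-1}},\qquad 1/\ell_h\le v_h\le C,\qquad h^{d-1}\ln\ell_h\to0,$$
*such that the following holds.*

*i. The laws of $X^{\pm,0}_{\ell_h}$ converge to $\mu_\pm$.*

*ii. The dynamics can be coupled with a Poisson process of intensity $J_h$ on $\mathbb R^d\times[0,\infty)$, with arrival time $\Theta$ for the velocity $v_h$, as follows. For every $A>0$, with probability tending to one, simultaneously for all sites $|x|\le At_h$ and all $t\in[\ell_h,At_h]$,*
$$X_t(x)=\begin{cases}X_t^{-,t-\ell_h}(x)&\text{if }t\le(1-\gamma_h)\Theta(x)-\ell_h,\\[2pt] X_t^{+,t-\ell_h}(x)&\text{if }t\ge(1+\gamma_h)\Theta(x)+\ell_h.\end{cases}$$

Let $g_h(t)$ be the fraction of metastable phase at time $t$, that is, $(m^*-\mathbb E X_t(0))/(2m^*)$ truncated to $[0,1]$.

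**Corollary 1.2.** *Uniformly in $t\ge\ell_h$,*
$$e^{-CJ_ht^{d+1}}-o(1)\le g_h(t)\le e^{-(t/t_h)^{d+1}}+o(1).\tag{1.1}$$
*The upper bound is an equality along any sequence of fields for which $H$ is convex. Moreover, for every $s>1$,*
$$g_h(st)\le g_h(t)^{s^{d+1}}+o(1).\tag{1.2}$$
*In particular, there is no time scale $t'_h$ such that $g_h(st'_h)\to e^{-s}$ for all $s>0$.*

**Comments:**

i. The corollary answers the question of [GMV], in every dimension: the exponential law does not survive in infinite volume.

ii. The right-hand side of (1.1) is the Kolmogorov–Johnson–Mehl–Avrami formula. It assumes that droplets grow through each other without interacting. If $H$ is not convex, re-entrant corners can fill faster. We expect, but do not prove, that this happens for $d\ge3$ at low temperature, where facets should be much slower than other orientations. Its effect in a related model is analysed in [BGMRS]. This is why our proof avoids any bound on $\max v_h/\min v_h$ that is uniform in $h$.

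iii. By (1.1), the transition occurs at time $J_h^{-1/(d+1)+o(1)}$. We do not compute $J_h$ or $v_h$. For $d=2$, the limit of $h\ln J_h$ follows from [SS].

Section 2 collects our tools. Section 3 studies the macroscopic free energy landscape. Section 4 bounds local relaxation times, and Section 5 proves the main results.

## 2 Tools, notation and strategy

### 2.1 Dynamical tools

We set $N=1/h$ and $\Gamma=N^{d-1}$. All statements are for $N$ large. We write $|x|$ for the supremum norm, $B(x,r)$ for lattice balls, $B(r)=B(0,r)$ and $Q_r=(-r,r)^d$. Constants $c,C$ depend only on the model. Primed constants may also depend on other fixed parameters.

There is an integer $\kappa$ such that, with probability at least $1-e^{-t}$, no chain of successive clock rings joins $x$ to $B(x,\kappa t)^c$ in a given time interval of length $t\ge1$. We use this *finite speed of propagation* freely, in particular to pass from tori to $\mathbb Z^d$.

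If an event $E$ depends on $n$ spins, the process stays in $E$ for a time $1/n$ after entering it with probability at least $c$. Hence
$$\mathbb P(\exists t\in[s,s']:\sigma_t\in E)\le Cn\int_s^{s'+1}\mathbb P(\sigma_t\in E)\,dt.\tag{2.1}$$

Let $\mu$ be a Gibbs measure on a finite set or a torus. We write $\|\cdot\|$ for the norm of $L^p(\mu)$, where **$p$ may be either 1 or 2**. We set $\nabla_xg(\sigma)=g(\sigma^x)-g(\sigma)$ and $\mathcal G_B(g)=\sum_{x\in B}\|\nabla_xg\|$, and we omit $B$ when it is the whole system.

Let $\mu_Bg$ be the conditional expectation given the spins outside $B$. If $B$ lies in a cube of side $\ell$, lexicographic canonical paths ([Mar], or Lemma 2.4 of [GMV]) give
$$\|g-\mu_Bg\|\le e^{C\ell^{d-1}}\mathcal G_B(g).\tag{2.2}$$
By Minkowski's inequality, a bound of this type that holds for all boundary conditions also holds in any larger system.

By reversibility and attractiveness, a monotone density with respect to $\mu$ stays monotone under the dynamics (compare [PW]). If $\nu_t=f_t\mu$ is such an evolution, all terms of the Dirichlet form $\mathcal E(f_t,\sigma_x)$ have the same sign. So $\nu_t$ is stochastically monotone in $t$ and
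$$\|\nabla_xf_t\|_1\le C\,|\partial_t\nu_t(\sigma_x)|.\tag{2.3}$$
The plus configuration has an increasing density. The measure $\mu_S^-$, extended by minus spins, has a decreasing density for every $S$, including $S=\emptyset$.

### 2.2 Equilibrium estimates

A *domain* $\Omega$ is a bounded open convex neighbourhood of the origin. We write $N\Omega$ also for its set of lattice points. The *profile* of $\sigma$ is
$$u_\sigma(y)=\tfrac12\big(1+\sigma(\lfloor Ny\rfloor)/m^*\big).$$
Profiles lie in a ball of $L^\infty(\Omega)$, which is compact for the weak-$*$ topology. We identify a set with its indicator, and a set of profiles with the corresponding event. We use two known results.

**(W)** There is an anisotropic perimeter $P$, associated with a norm on $\mathbb R^d$, such that for every cube $Q$ the profile under $\mu^-_{NQ}$ at zero field satisfies a large deviation principle (LDP) with speed $\Gamma$. The rate is $P(U)$ at sets $U\subset Q$ and is infinite at all other profiles.

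This is [CP] (see also [Bo1]), valid for all $\beta>\beta_c$ by [Bo2, Bo3]. For a treatment including $d=2$, see [Wou].

**(F)** Consider the FK-Ising measure on $B(4\ell)$, with any boundary condition and $\ell$ large. With probability at least $1-e^{-c\ell}$, its restriction to $B(2\ell)$ has at most one cluster of diameter at least $\ell/2$. The probability of an increasing event depending on $B(\ell)$ varies by at most $e^{-c\ell}$ with the boundary condition.

See [Pis, Bo2] and Corollary 1.4 of [DGR] for $d\ge3$, and [CoM, Ale] for $d=2$.

Put $\mathsf m=\beta m^*$. By Varadhan's lemma, a field $\theta/N$ changes the rate in (W) into $F_\theta(U)=P(U)-\theta\mathsf m|U|$, up to a constant. We write $F=F_1$. These functionals are submodular:
$$F(U\cup V)+F(U\cap V)\le F(U)+F(V).$$

Let $W$ be the open Wulff shape of unit volume and $w=P(W)$, so that $P(U)\ge w|U|^{(d-1)/d}$. If $W'$ is a translate of $rW$ and $V\subset W'$, then $F(V)\ge(w/r-\mathsf m)|V|$, with equality for $V=W'$. By submodularity,
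$$F(U\cup W')\le F(U)-\tfrac{\mathsf m}2|W'\setminus U|\qquad\text{if }r\ge2w/\mathsf m.\tag{2.4}$$
We set $r_0=3w/\mathsf m$.

Let $A_s$ be either $Q_s$ or a shell $\{y:||y|-r|<s\}$, and let $a(s)=|U\cap A_s|$. By the coarea formula, for almost every $s$,
$$F_\theta(U)-F_\theta(U\setminus A_s)\ge F_\theta(U\cap A_s)-Ca'(s).\tag{2.5}$$
In particular, for every small $\delta_0>0$ there is $c_0\in(0,1)$ such that, for $|\theta|\le1$,
$$|U\cap Q_1|\ge\tfrac{\delta_0}5,\quad|U\cap Q_2|\le4^d\delta_0\quad\Longrightarrow\quad\exists s\in(1,2):\ F_\theta(U\setminus Q_s)\le F_\theta(U)-2c_0.\tag{2.6}$$
Indeed, at an $s$ with $a'(s)\le4^d\delta_0$, the gain is at least $w(\delta_0/5)^{(d-1)/d}-C\delta_0$. We fix such a $\delta_0$.

Finally, the local amount of plus phase is measured by
$$\rho_{x,\ell}(\sigma)=\ell^{-d}\sum_{y\in B(x,\ell)}\tfrac12(1+\sigma_y/m^*),\qquad\rho_x=\rho_{x,N}.$$

### 2.3 Swapping two copies

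We use cluster swapping, introduced by Sheffield [She]; see [AHP] for its use in Ising models. Let $\sigma,\sigma'$ be independent with laws $\mu_\Lambda^\eta,\mu_\Lambda^{\eta'}$. Open each edge $xy$ with $\sigma_x=\sigma_y\ne\sigma'_x=\sigma'_y$ independently with probability $1-e^{-2\beta}$, and close the others. We call $\mathbf P$ the resulting law.

In the weight of a configuration, an open edge contributes $1-e^{-2\beta}$. The closed edges and the field contribute factors that depend only on $\sigma+\sigma'$. So exchanging the two copies on a cluster that does not reach $\Lambda^c$ preserves the weight, and closing an edge changes it by a constant factor.

This symmetry gives
$$\mathbf P(x\leftrightarrow\Lambda^c)=\tfrac12\big(\mu_\Lambda^\eta(\sigma_x)-\mu_\Lambda^{\eta'}(\sigma_x)\big)\qquad\text{if }\eta\ge\eta'.\tag{2.7}$$
The probability of a connection inside $\{\sigma>\sigma'\}$ increases with $\eta$ and decreases with $\eta'$. Hence, with $\Delta^\pm(\eta)=\frac12|\mu_\Lambda^\eta(\sigma_x)-\mu_\Lambda^\pm(\sigma_x)|$, we have for arbitrary $\eta,\eta'$ and for both signs
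$$\mathbf P(x\leftrightarrow\Lambda^c)\le\Delta^\pm(\eta)+\Delta^\pm(\eta').\tag{2.8}$$

Given $k$, call a site *long* if its cluster has diameter larger than $k$. In the next two lemmas the field is $\theta/N$ with $|\theta|\le1$.

**Lemma 2.1.** *Let $\Omega$ be a domain, $S\subset\Omega$ measurable and $\zeta>0$. For every large enough $k$ and all boundary conditions on $N\Omega$, with probability at least $1-e^{-c'N^d}$,*
$$\big|\{y\in S:\lfloor Ny\rfloor\text{ is long}\}\big|\le m^*\min\Big\{\int_S(u_\sigma+u_{\sigma'}),\ \int_S(2-u_\sigma-u_{\sigma'})\Big\}+\zeta.$$

**Proof:** Condition on the spins in the hyperplanes $\{x_i\in k\mathbb Z\}$. The cells between them are independent, and a long site in a cell is connected to the boundary of that cell. Bound the probability of this connection by (2.8). The average of $\mu^\pm_{\rm cell}(\sigma_x)$ over a cell tends to $\pm m^*$ as $N$ and then $k$ tend to infinity. So the inequality holds, with $\zeta/2$, for the conditional means of the three integrals. Hoeffding's inequality concludes. ∎

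In particular, if the two profiles are close enough to sets $U,U'$, the long sites in $S$ have volume at most $|S\cap(U\triangle U')|+\zeta$, outside an event of probability $e^{-c'N^d}$.

Let $S\subset\Lambda$ be such that no open edge can join $S$ to $\Lambda^c$. To *cut and swap on $S$* means the following.

1. Take the clusters of the configuration restricted to $S$ that have diameter larger than $k$, and close all edges from them to $\Lambda\setminus S$.
2. Exchange the copies on all clusters contained in $S$.

This exchanges the copies at all sites of $S$ farther than $k+1$ from $\Lambda\setminus S$, and changes no spin outside $S$. Suppose at most $m$ long sites of $S$ have a neighbour in $\Lambda\setminus S$. Then the image determines the preimage up to the states of $2dm$ edges. Therefore
$$\text{the image of }\mathbf P\text{ restricted to this event is at most }C^m\,\mathbf P.\tag{2.9}$$

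### 2.4 Large deviations with arbitrary boundary conditions

Consider a sequence $N\to\infty$, with arbitrary boundary conditions on $N\Omega$ and fields $\theta_N/N$, where $\theta_N\to\theta$. By compactness it has a subsequence along which the profile satisfies an LDP with speed $\Gamma$ and some rate $I$ ([DZ], Lemma 4.1.23). We call it an *LD sequence*. A bound that holds eventually along every LD sequence holds uniformly in the boundary condition.

**Lemma 2.2.** *The rate $I$ is finite exactly at the sets of finite perimeter. For such sets,*
$$I(U)-I(U')=F_\theta(U)-F_\theta(U')\qquad\text{whenever }U\triangle U'\Subset\Omega.$$

**Proof:** Let $Q\Supset\Omega$ be a cube. Changing the boundary condition on $N\Omega$ changes probabilities by a factor at most $e^{C'\Gamma}$. So the first claim follows from (W).

Let $\sigma$ have the given law and let $\sigma'$ have law $\mu^-_{NQ}$. Consider the event that their profiles are close to $U$ and $U'$. Take $s_0<1$ with $U\triangle U'\subset s_0\Omega$. By Lemma 2.1, we may assume that $N(\Omega\setminus s_0\Omega)$ contains at most $\zeta N^d$ long sites.

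Among the sets $sN\Omega$ with $s_0<s<(1+s_0)/2$, choose $c'N$ with disjoint inner boundaries. One of these boundaries carries at most $C'\zeta\Gamma$ long sites. Cut and swap on the corresponding set. The new profiles are close to $U'$ and $U$. By (2.9) and the two LDPs,
$$I(U')+F_\theta(U)\le I(U)+F_\theta(U')+C'\zeta.$$
Let $\zeta\to0$, then exchange the roles of $U$ and $U'$. ∎

For $\theta=1$ and $\Omega=rW$ with $r\ge r_0$, this lemma and (2.4) give
$$I(U)\ge\tfrac{\mathsf m}2|\Omega\setminus U|.\tag{2.10}$$

### 2.5 Strategy and constants

The key result is Proposition 4.8: a region forgets its past quickly unless a supercritical droplet appears in it. The obstacle is that, for $d\ge3$, we cannot exclude extended local minima of $F$ other than the two phases. We show instead that such a minimum has a part whose removal releases much free energy, and that a law with a decreasing density gives it very little weight.

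Loss of memory then makes nucleation a local event, so that it is Poissonian. It also bounds the width of a front, so that the position of the front concentrates.

By (2.2), we can fix $C_1\ge1$ such that the mixing time in $r_0NW$ is at most $e^{C_1\Gamma}/N^d$. We set $M=100(d+1)C_1$. We then take $\epsilon>0$ small with respect to $c_0$. **The letter $K$ denotes a quantity bounded by $e^{C\epsilon\Gamma}$, which may change from line to line.** Here $C$ does not depend on $\epsilon$.

## 3 The macroscopic landscape

In this section $\theta=1$.

### 3.1 Moving between close profiles

Along an LD sequence, call a set $U$ *stable* if $I(U)<\infty$ and $I(U)\le I(V)$ whenever $|U\triangle V|\le\delta$.

**Lemma 3.1.** *One can choose $\delta=\delta(\epsilon)>0$, independently of $\Omega$, so that the following holds along any LD sequence.*

*i. Every profile that is not a stable set has a neighbourhood $\mathcal A$ such that, for some $c'>0$ and all $g$,*
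$$\|g1_{\mathcal A}\|\le K\mathcal G(g)+e^{-c'\Gamma}\|g\|.$$

*ii. Every stable set $U$ has a neighbourhood $\mathcal A$ such that*
$$\|g1_{\mathcal A}\|\le K\mathcal G(g)+K\|g1_{E_N}\|+e^{-\Gamma}\|g\|$$
*for all $g$, provided that $\mu(E_N\cap\mathcal A')\ge e^{-(I(U)+o(1))\Gamma}$ for every neighbourhood $\mathcal A'$ of $U$.*

**Proof:** Fix $a=a(\epsilon)\in(0,1)$ so that the constant in (2.2) is at most $e^{\epsilon\Gamma}$ for cubes of side $5aN$.

*Rare events.* Let $\bar g$ be the conditional expectation of $g$ given the spins on a grid of hyperplanes with mesh $aN$. By (2.2), $\|g-\bar g\|\le K\mathcal G(g)$. Each configuration of the grid has probability at least $e^{-C'\Gamma}$. Hence
$$\mu(E)\le e^{-(C'+2)\Gamma}\quad\Longrightarrow\quad\|g1_E\|\le K\mathcal G(g)+e^{-\Gamma}\|g\|.\tag{3.1}$$
This proves i at the profiles of infinite rate.

*A path between the two copies.* Let $I(U)<\infty$, and let $U'$ minimize $I$ on $\{V:|V\triangle U|\le\delta\}$. If $U$ is stable, take $U'=U$. The compact set $\{u:1_{U\cap U'}\le u\le1_{U\cup U'}\}$ has a neighbourhood $\mathcal N$ with $\mu(\mathcal N)\le e^{-(I(U')-\epsilon)\Gamma}$.

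Take two copies with the same boundary condition, and small neighbourhoods $\mathcal A,\mathcal A'$ of $U,U'$. Let $\mathcal O$ be the event that $\sigma\in\mathcal A$, $\sigma'\in\mathcal A'$ and at most $2\delta N^d$ sites are long.

Partition $\mathbb Z^d$ into cubes of side $\lceil aN\rceil$. On $\mathcal O$, one of the diagonal shifts of this partition has at most $m=4d\delta\Gamma/a$ long sites on the boundaries of its cubes. We choose $\delta$ so that $C^m\le e^{\epsilon\Gamma}$ in (2.9).

Let $(\xi_i,\xi'_i)$ be obtained from the initial pair by cutting and swapping on the part of $N\Omega$ covered by the first $i$ cubes. The sequence $\xi_i$ goes from $\sigma$ to $\sigma'$. Two consecutive terms agree outside a cube $B_i$ of side $2aN$, so that
$$|g(\xi_i)-g(\xi_{i+1})|\le|g-\mu_{B_i}g|(\xi_i)+|g-\mu_{B_i}g|(\xi_{i+1}).$$
If $\mathcal A,\mathcal A'$ are small enough, all the $\xi_i'$ belong to $\mathcal N$. Summing over the shifts and over $i$, and using (2.9) and (2.2), we get
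$$\big\|(g(\sigma)-g(\sigma'))1_{\mathcal O}\big\|_{L^p(\mathbf P)}\le K\mu(\mathcal N)^{1/p}\mathcal G(g).$$

*Conclusion.* Put $A'=\mathcal A'$ in case i and $A'=\mathcal A'\cap E_N$ in case ii. Let $E$ be the set of $\sigma\in\mathcal A$ such that $\mathbf P(\mathcal O,\sigma'\in A'\mid\sigma)<\mu(A')/2$. By Lemma 2.1, $\mu(E)\le e^{-c'N^d}$, so (3.1) applies to $E$. On the other hand,
$$(\mu(A')/2)^{1/p}\|g1_{\mathcal A\setminus E}\|\le K\mu(\mathcal N)^{1/p}\mathcal G(g)+\mu(\mathcal A)^{1/p}\|g1_{A'}\|.$$
We have $\mu(\mathcal N)/\mu(A')\le K$. For $\mathcal A$ small enough, the ratio $\mu(\mathcal A)/\mu(A')$ is at most $e^{-c'\Gamma}$ in case i and at most $K$ in case ii. ∎

### 3.2 Stable sets

Call a set $U\subset Q_R$ of finite perimeter *excessive* if there is $U'\subset U$ with $U\setminus U'\Subset Q_R$ and $F(U')<F(U)-M-3$.

**Lemma 3.2.** *If $R$ is large enough, depending on $\delta$, then every stable $U\subset Q_R$ is excessive, or contains $Q_{R/2}$, or does not meet $Q_1$, up to null sets.*

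**Proof:** By Lemma 2.2, $F(U)\le F(V)$ if $U\triangle V\Subset Q_R$ and $|U\triangle V|\le\delta$.

By (2.4), a translate $W'\Subset Q_R$ of $r_0W$ with $|W'\setminus U|<\delta$ is contained in $U$. If such a translate exists, then by continuity and connectedness all the translates $W'\Subset Q_R$ are contained in $U$, and $U\supset Q_{R/2}$. We assume from now on that there is none.

*Step 1: we show that $F(U\cap Q_r)\ge c'|U\cap Q_r|$ for $r\le3R/4$, with $c'=c'(\delta)>0$.*

Take $b$ with $r_0W\subset Q_b$, and a small $\zeta>0$. Let $y_0=0,y_1,\dots,y_n$ be a walk in $Q_{b+1}$ that visits all of $\zeta\mathbb Z^d\cap Q_{b+1}$ and has total length at most $C'(\zeta)$. We take its steps $z_j=y_{j+1}-y_j$ very small, in particular so that $|U\triangle(U+z_j)|\le\delta$. Set
$$V_j=Q_r\cap\bigcap_{i\le j}(U-y_i).$$
The set $V=V_j+y_{j+1}$ is contained in $U+z_j$, so that $F(U\cup V)\ge F(U)$. Submodularity gives $F(U\cap V)\le F(V)$, that is, $F(V_{j+1})\le F(V_j)$.

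Also $V_j\setminus V_{j+1}\subset V_j\setminus(V_j-z_j)$, and the latter set has volume at most $C|z_j|P(V_j)$. Hence $|V_j|\ge c'(\zeta)|V_0|$ up to the first index $j$ with $P(V_j)\ge2\mathsf m|V_j|$. If this index exists, then $F(V_0)\ge F(V_j)\ge\mathsf m|V_j|$, as claimed.

Otherwise $P(V_n)<2\mathsf m|V_n|$. Summing the relative isoperimetric inequality over a partition into cubes of side $\zeta$, we find a cube in which $V_n$ has density at least $1-C\zeta$. Since $U\supset V_n+y_i$ for all $i$, the set $U$ covers a translate of $Q_b$ up to volume $C\zeta$. This was excluded if $C\zeta<\delta$.

*Step 2: bounded mass.* Suppose that $U$ is not excessive, and let $m(r)=|U\cap Q_r|$. By Step 1 and (2.5),
$$Cm'(r)\ge c'm(r)-M-3\qquad\text{for a.e. }r\le3R/4.$$
If $c'm(R/2)\ge M+4$, the right-hand side grows exponentially on $[R/2,3R/4]$. For large $R$ this contradicts $m(r)\le(2r)^d$. So $m(R/2)\le C'(\delta)$.

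*Step 3: an empty shell.* Some shell $A_1=\{||y|-r|<1\}$, with $2\le r\le R/2-1$, satisfies $a(1)\le C'/R$ in the notation of (2.5). For large $R$, stability, (2.5) and the Wulff inequality give $Ca'(s)\ge\frac w2a(s)^{(d-1)/d}$ on $(0,1)$. If $a(1/2)>0$, this forces $a(1)\ge c$. Hence $a(1/2)=0$.

We can then dilate $U_0=U\cap Q_r$ without touching the rest of $U$. So $s\mapsto s^{d-1}P(U_0)-s^d\mathsf m|U_0|$ has a local minimum at $s=1$. When its first derivative vanishes there, its second derivative is $-d\mathsf m|U_0|$. Thus $|U_0|=0$. ∎

### 3.3 Excessive sets are not seen

Call a family of laws $\nu$ *admissible* if two conditions hold.

- Their conditional laws in $NQ_R$ have decreasing densities with respect to the Gibbs measures.
- For all measurable $S\subset Q_R$ and $\zeta>0$, we have $\Gamma^{-1}\ln\nu(\int_Su\le-\zeta)\to-\infty$, uniformly over the family.

The laws at times $t\ge N$ of the processes started from the measures $\mu_S^-$ are admissible, on any large torus. The first condition was noted in Section 2.1. For the second, bound the process from below by independent dynamics with minus boundary conditions in cells of large fixed side, and use Hoeffding's inequality.

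**Lemma 3.3.** *Every excessive $U$ has a neighbourhood $\mathcal A$ such that $\nu(\mathcal A)\le e^{-M\Gamma}$ for every admissible family.*

**Proof:** For $\lambda>0$, put
$$\psi=\exp\Big(-\lambda\Gamma\int_{Q_R\setminus U}u\Big),\qquad A=\Big\{\int_U(1-u)\le1/\lambda\Big\}.$$
The measure $\tilde\mu\propto\psi\mu^\eta_{NQ_R}$ is ferromagnetic and $A$ is increasing. So $\tilde\mu(A)$ decreases with $\lambda$.

Along an LD sequence, the decay rate of $\tilde\mu(A)$ is at least
$$\inf_{V\in A}\big(I(V)+\lambda|V\setminus U|\big)-I(U').$$
By lower semicontinuity this tends to $I(U)-I(U')>M+3$ as $\lambda\to\infty$. By the monotonicity in $\lambda$, one value of $\lambda$ therefore gives $\tilde\mu(A)\le e^{-(M+2)\Gamma}$ for all large $N$ and all $\eta$.

The F​KG inequality for $\tilde\mu$ now yields $\nu(\psi1_A)\le e^{-(M+2)\Gamma}\nu(\psi)$. Admissibility gives $\nu(\psi)\le e^\Gamma$. We take for $\mathcal A$ the interior of $A\cap\{\psi\ge e^{-\Gamma}\}$. ∎

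## 4 Upper bounds for local relaxation times

### 4.1 From profiles to spins

Set $\ell_1=N^{1/(2d)}$, and let $\mathcal L_x$ be the event $\{x\leftrightarrow B(x,\ell_1)^c\}$.

**Lemma 4.1.** *For $\sqrt N\le\ell\le N$, field $\pm h$ and any two boundary conditions on $B(x,2\ell)$,*
$$\mathbf P\big(\mathcal L_x,\ \rho_{x,\ell}(\sigma)\le\delta_0,\ \rho_{x,\ell}(\sigma')\le\delta_0\big)\le e^{-N^c}.$$

**Proof:** Take $x=0$ and $\Lambda=B(\ell_1)$. Let $\ell_0$ be the largest number of the form $2^{-j}\ell$ with $\ell_0^{d+1}\le\ell_1$. Let $E$ be the event that $B(y,\ell_0)$ has non-negative magnetization for some $y\in B(\ell_1/2)$.

Lemma 2.2 at scale $r$ and (2.6) show that, for large $r\le N$ and any boundary condition,
$$\mu(\rho_{y,2r}\le2\delta_0,\ \rho_{y,r}\ge\delta_0)\le e^{-c_0r^{d-1}}.$$
The event $\{\rho_{0,\ell}\le\delta_0\}$ is contained in an event $E_0$, measurable outside $\Lambda$, on which $\rho_{y,\ell}\le2\delta_0$ for all $y\in\Lambda$. Iterating from scale $\ell$ down to scale $\ell_0$, we get $\mu(E\cap E_0)\le e^{-N^c}$.

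Since $h|\Lambda|\to0$, the field changes probabilities in $\Lambda$ by bounded factors. By (2.8), it therefore suffices to prove, at zero field and for every $\eta$, that
$$\Delta^-(\eta)\le C\mu_\Lambda^\eta(E)+Ce^{-c\ell_0}.\tag{4.1}$$

We use the Edwards–Sokal coupling of $\mu_\Lambda^\eta$. In the rest of this proof, clusters are FK clusters. Call a cluster *large* if its diameter is at least $\ell_0/2$. Call $y$ *good* if the restriction of the configuration to $B(y,2\ell_0)$ has at most one large cluster.

Let $E'$ be the event that some good $y\in B(\ell_1/2)$ lies in a large cluster that is not connected to the minus part of the boundary. Given the edges, that cluster is plus with probability at least $1/2$. The other clusters meeting $B(y,\ell_0)$ have independent symmetric signs. Thus $\mathbb P(E')\le4\mu_\Lambda^\eta(E)$.

Let $\mathcal C$ be the cluster of the plus part of the boundary. Given $\mathcal C$, the other edges follow an FK measure. We claim that
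$$\mathbb P\big(\mathcal C\cap B(\ell_1/4)\ne\emptyset,\ E'\text{ fails}\big)\le e^{-c\ell_0}.\tag{4.2}$$
The proof is a version of the minimal section argument of [Bo1].

On this event, no site of $\mathcal C\cap B(\ell_1/2)$ is good. By polynomial volume growth, there is $r\in[\ell_1/4,\ell_1/2-5\ell_0]$ such that, with $n=|\mathcal C\cap B(r)|\ge1$, the shell $B(r+5\ell_0)\setminus B(r)$ contains at most $Cn\ell_0\ln\ell_1/\ell_1$ sites of $\mathcal C$.

Close all edges at the sites of $\mathcal C$ on the outermost layer of this shell. The number of preimages and the change of weight cost at most $\exp(Cn\ell_0^{-d}\ln^2\ell_1)$. The new cluster $\mathcal C$ avoids $B(r+5\ell_0)$, and $B(r)$ still has $n$ sites that are not good. By (F), applied in disjoint boxes, this has probability at most
$$(C\ell_1^de^{-c\ell_0})^{\lceil cn/\ell_0^d\rceil}.$$
Summing over $r$ and $n$ gives (4.2).

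Finally, condition on a cluster $\mathcal C$ that avoids $B(\ell_1/4)$. By (F), the origin is good and lies in a large cluster with probability at least $-\mu_\Lambda^-(\sigma_0)-Ce^{-c\ell_0}$. It is then connected to the minus boundary, unless $E'$ occurs. This proves (4.1). ∎

### 4.2 The stable phase

Let $\mathsf W=R_0NW$ and $\mathsf w=\frac12R_0NW$. Let $A$ be the increasing event that $\int_{W'}(1-u)\le\delta/2$ for some translate $W'\subset\frac12R_0W$ of $r_0W$. By (2.10), we can fix $R_0=R_0(\delta)$ so large that
$$\mu_{\mathsf w}^-(A^c)+\mu_{\mathsf w}^-\Big(\max_{y\in\mathsf w}\rho_y<1\Big)\le e^{-4M\Gamma}.\tag{4.3}$$
We then fix $R$ as in Lemma 3.2, with $2R_0W\subset Q_{R/2}$.

**Lemma 4.2.** *For $\mu=\mu_{\mathsf W}^\eta$ with any $\eta$, and any probability $\nu=f\mu$,*
$$\|f-1\|_1\le K\sum_x\|\nabla_xf\|_1+C\nu(A^c)+Ce^{-4M\Gamma}.$$
*Moreover, $\mu^+_{\mathsf W}(\sigma_0)-\mu^-_{\mathsf W}(\sigma_0)\le e^{-N^c}$.*

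**Proof:** As at the start of the proof of Lemma 3.2, the only stable set in $A$ is the whole domain. By (2.10), each of its neighbourhoods has probability tending to one.

Let $m\le2$ be a median of $f$, and let $g=(f-m)_\pm$. Cover the compact set $A$ by finitely many neighbourhoods from Lemma 3.1, taking $E_N=\{g=0\}$ in case ii. We get
$$\|g\|\le K\mathcal G(f)+\|g1_{A^c}\|+o(1)\|g\|.$$
The first claim follows, since $\|f-1\|_1\le2\|f-m\|_1$ and $\mu\ge\mu_{\mathsf w}^-$. The second claim follows from (2.7), (2.10) and Lemma 4.1 applied to the flipped spins. ∎

Consider the dynamics in $\mathsf W$ with minus boundary conditions, started from plus or from $\mu_{\mathsf w}^-$. In both cases its law $\nu_t$ dominates $\mu^-_{\mathsf w}$. By (2.3) and Lemma 4.2, the function $e(t)=\sum_x|\nu_t(\sigma_x)-\mu^-_{\mathsf W}(\sigma_x)|$ satisfies
$$e(t)\le-Ke'(t)+C|\mathsf W|\big(\nu_t(A^c)+e^{-4M\Gamma}\big).\tag{4.4}$$
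So there is $T_0\le K$ such that, at time $T_0$, these two processes and the stationary one coincide with probability at least $1-e^{-3M\Gamma}$.

**Definition 4.3.** A configuration $\eta$ has a *seed* at $x$ if two conditions hold.

- We have $\rho_y(\eta)\ge1$ for some $y\in x+\mathsf w$.
- The dynamics in $x+\mathsf W$ with minus boundary conditions, started from $\eta$ and from plus, differ at time $T_0$ with probability at most $e^{-M\Gamma}$.

This is an increasing local event. By (4.3) and Markov's inequality, it has probability at least $1-e^{-M\Gamma}$ under any law that dominates $\mu^-_{x+\mathsf w}$. The next statement is a pathwise form of the growth estimates of [SS, BGW].

**Proposition 4.4.** *There is $T_1\le K$ with the following property. If $\eta$ has a seed at $0$ and $t\ge T_1(1+|x|)$, then, with probability at least $1-K(1+|x|)e^{-M\Gamma}$, the configuration $X_t^{\eta,0}$ has a seed at $x$ and*
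$$X_t^{\eta,0}(x)=X_t^{+,t-T_1}(x).$$
*Moreover, at time $e^{C_1\Gamma}$ the process $X$ has a seed at $0$ with probability tending to one.*

**Proof:** Up to an error $2e^{-M\Gamma}$, the law of $X^{\eta,0}_{T_0}$ dominates $\mu_{\mathsf w}^-$. So it suffices to consider the process $\sigma$ started from $\mu_{\mathsf w}^-$.

For $|y-y'|\le1$ we have $\mu^-_{y+\mathsf W}\ge\mu^-_{y'+\mathsf w}$. By induction, the law of $\sigma_t$ dominates $\mu^-_{y+\mathsf w}$ for $t\ge T_0|y|$, up to an error $|y|e^{-3M\Gamma}$. This gives the seed at $x$.

Let $s\ge T_0(|x|+N^{d+1})$ and set $e_t(y)=\mathbb E[X^{+,s}_{s+t}(y)-\sigma_{s+t}(y)]$. This quantity is non-negative and non-increasing in $t$. Apply Lemma 4.2 to both processes in $y+\mathsf W$, conditionally on the outside. With (2.3), we get for $y\in B(x,N^{d+1})$
$$e_t(y)\le e^{-N^c}\sum_{z\in\partial(y+\mathsf W)}e_t(z)-K\sum_{z\in y+\mathsf W}\partial_te_t(z)+K(1+|x|)e^{-3M\Gamma}.$$
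Hence $S_t=\sum_ye^{-|y-x|/N}e_t(y)$ satisfies
$$S_t\le\tfrac12S_t-KS_t'+K(1+|x|)e^{-3M\Gamma}.$$
After a time at most $K$ we thus have $e_t(x)\le K(1+|x|)e^{-3M\Gamma}$. This proves the first claim for a large enough $T_1$.

For the last claim, the law of $X$ at time $\frac12e^{C_1\Gamma}$ dominates $\mu^-_{r_0NW}$ up to $o(1)$. Starting from this measure, $\nu_t(A^c)\le e^{-c'\Gamma}$ by (2.10). So (4.4) shows that $\mu^-_{\mathsf W}$ is reached, up to $o(1)$, within a time $K$. ∎

### 4.3 The metastable phase

In this subsection $\mu$ is the Gibbs measure on a torus, large enough to contain the balls that appear.

**Lemma 4.5.** *There is a set $\mathcal X$ of profiles on $Q_R$, with probability at most $C'e^{-M\Gamma}$ under admissible laws, such that the following holds. Let $Z_x$ be the event that there is a seed at $x$ or that the profile centred at $x$ lies in $\mathcal X$. Set*
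$$\mathcal D_B(g)=\sum_{x\in B}\big(\|\nabla_xg\|+\|g1_{Z_x}\|\big).$$
*Then, for all $g,g'$ of norm one,*
$$\big\|g(\sigma)g'(\sigma')1_{\mathcal L_x}\big\|_{L^p(\mathbf P)}\le K\mathcal D_{B(x,N^2)}(g)+K\mathcal D_{B(x,N^2)}(g')+e^{-N^c}.\tag{4.5}$$

**Proof:** Let $a$ be as in the proof of Lemma 3.1. Consider the compact set of profiles on $Q_R$ with $\int_{Q_a}u\ge\delta_0a^d/2$. To each excessive set in it, assign the neighbourhood of Lemma 3.3.

We claim that any other profile in it has a neighbourhood $\mathcal A$ such that, for all boundary conditions on $NQ_R$,
$$\|g1_{\mathcal A}\|\le K\mathcal G(g)+K\|g1_{\{\text{seed at }0\}}\|+e^{-c'\Gamma}\|g\|.$$
If not, we let $\mathcal A$ shrink and $c'$ tend to $0$, and we extract an LD sequence of counterexamples.

If the profile is not stable along this sequence, we contradict Lemma 3.1 i. If it is stable, it contains $Q_{R/2}$ by Lemma 3.2. Given any configuration outside $\mathsf W$, with probability tending to one there is a seed at $0$ and the profile in $R_0W$ is close to $1$. So the seed event satisfies the hypothesis of Lemma 3.1 ii, which again gives a contradiction.

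Extract a finite cover, and let $\mathcal X$ be the union of its excessive neighbourhoods. We obtain
$$\|g1_{\{\rho_{x,aN}>\delta_0\}}\|\le K\mathcal D_{B(x,N^2)}(g)+e^{-c'\Gamma}\|g\|.$$
It remains to treat the part of $\mathcal L_x$ on which both copies satisfy $\rho_{x,aN}\le\delta_0$. There we replace $g,g'$ by their conditional expectations given the outside of $B(x,2aN)$. We bound the error by (2.2) and the main term by Lemma 4.1. ∎

Our metastable state is a softly restricted ensemble:
$$\pi\propto\mu\,\exp\Big\{-\frac\lambda N\sum_x(\rho_x-\delta_0)_+\Big\},$$
where $\lambda$ is a large constant. We write $\pi=\varphi^p\mu$.

**Lemma 4.6.** *Conditionally on any configuration outside $B(x,5N)$, we have $\pi(\rho_x\ge\delta_0/4)\le e^{-c_0\Gamma}$.*

**Proof:** Along a subsequence, the conditional law satisfies an LDP on $Q_5$ with rate $I+\Phi$, up to an additive constant. Here $\Phi$ is the limit of the penalty. It is bounded, continuous and increasing, and it contains the term
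$$\lambda\int_{Q_3}\big(|U\cap(y+Q_1)|-\delta_0\big)_+dy.$$
Suppose that $|U\cap Q_1|\ge\delta_0/5$. If $|U\cap Q_2|\le4^d\delta_0$, then (2.6) lowers $I+\Phi$ by $2c_0$. Otherwise, removing $U\cap Q_4$ lowers $\Phi$ by at least $\lambda(8^d-6^d)\delta_0$ and raises $I$ by at most $C$. For large $\lambda$, the rate at $U$ is at least $2c_0$ in both cases. ∎

The laws of $\pi$ given the outside of $B(N^2)$ form an admissible family. Indeed, the penalty is increasing, and it changes probabilities in $NQ_R$ by a factor at most $e^{C'\Gamma}$.

Let $\mathcal H_B$ be the space of functions $f$ such that $f/\varphi$ does not depend on the spins in $B$. Lemmas 3.3 and 4.6 give
$$\mathcal D_{\{x\}}(f)\le N^Ce^{-c_0\Gamma/p}\|f\|\qquad\text{if }f\in\mathcal H_B\text{ and }B(x,N^2)\subset B.\tag{4.6}$$

**Proposition 4.7.** *Let $r\ge1$, and let $\psi$ be a function of the spins in $B(r)$ with $|\psi|\le1$. For every $g$,*
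$$\Big|\|g\psi\|-\|g\|\,\|\varphi\psi\|\Big|\le K\mathcal D_{B(r+N^{d+3})}(g)+r^de^{-c_0\Gamma/3}\|g\|.$$

**Proof:** Put $G=g(\sigma)\varphi(\sigma')$. Let $\mathsf S_r$ exchange the copies on all clusters that meet $B(r)$. This map preserves $\mathbf P$.

Given $\ell$, let $\mathsf s_y$ exchange the copies on the cluster of $y$ if that cluster lies in $B(y,\ell)$ and $y$ is its first site in $B(r)$. Otherwise let $\mathsf s_y$ do nothing. Then
$$\|G-G\circ\mathsf S_r\|\le\sum_{y\in B(r)}\Big(\|G-G\circ\mathsf s_y\|+2\big\|G1_{\{y\leftrightarrow B(y,\ell)^c\}}\big\|\Big).\tag{4.7}$$

*Step 1: a weak inequality.* Let $r\le N^{d+3}$, and set
$$\tilde g(\sigma)=\mathbf E\big[(G\circ\mathsf S_{r+N^2})\,\varphi(\sigma')^{p-1}\mid\sigma\big].$$
After the swap, the spins of $\sigma$ in $B(r)$ appear only in the second copy, where they are surrounded by spins of $\sigma$. They play no role in deciding which other sites are swapped. Hence $\tilde g\in\mathcal H_{B(r)}$.

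By Hölder's inequality, $\|g-\tilde g\|\le\|G-G\circ\mathsf S_{r+N^2}\|$. Use (4.7) with $\ell=\ell_1$. Bound its first term by (2.2), and its second term by (4.5) and (4.6). This gives
$$v(r):=\operatorname{dist}(g,\mathcal H_{B(r)})\le K\mathcal D_{B(r+2N^2)}(g)+\tfrac13\|g\|.$$

*Step 2: removing the error.* Let $f$ be a closest point to $g$ in $\mathcal H_{B(r+3N^2)}$, which is a subspace of $\mathcal H_{B(r)}$. Apply Step 1 to $g-f$ and use (4.6):
$$v(r)\le K\mathcal D_{B(r+2N^2)}(g)+Ke^{-c_0\Gamma/2}\|g\|+\tfrac13v(r+3N^2).$$
Iterate this $N^d$ times. With $\ell=N^{d+2}$, we find for each $y$ a function $f_y\in\mathcal H_{B(y,2\ell)}$ such that $\|f_y\|\le2\|g\|$ and
$$\|g-f_y\|\le K\mathcal D_{B(y,N^{d+3})}(g)+Ke^{-c_0\Gamma/2}\|g\|.$$

*Step 3: large balls.* Use (4.7) with this $\ell$. In the term indexed by $y$, replace $g$ by $f_y$, at a cost $4\|g-f_y\|$. It remains to estimate two probabilities for two independent samples of $\pi$, given the outside of $B(y,2\ell)$.

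By (4.5) and (4.6), the event $\mathcal L_x$ has conditional probability at most $e^{-N^c}$ given the outside of $B(x,2N^2)$. If $y\leftrightarrow B(y,\ell)^c$, some $\mathcal L_x$ occurs on each of $\lceil\Gamma\rceil$ concentric spheres with spacing $3N^2$. This has probability at most $e^{-\Gamma}$.

Next, $\mathsf s_y$ leaves $f_y(\sigma)\varphi(\sigma')$ unchanged if, for all $x\in B(y,\ell+N)$, both copies have $\rho_x\le\delta_0$ before and after the swap. By Lemma 4.6, all these values are at most $\delta_0/4$ before the swap, except with probability $N^Ce^{-c_0\Gamma}$.

Lemma 2.1 also holds under $\pi$, since the local density of $\pi$ is at most $e^{C\Gamma}$. It shows that swapping one cluster changes $\rho_x$ by at most $\rho_x(\sigma)+\rho_x(\sigma')+\delta_0/8$, or by $o(1)$ if the cluster is not long. So the values remain below $\delta_0$.

The event where $f_y(\sigma)\varphi(\sigma')$ changes is invariant under $\mathsf s_y$. Its contribution is therefore at most $N^Ce^{-c_0\Gamma/2}\|g\|$.

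Thus $\|G-G\circ\mathsf S_r\|$ is bounded by the right-hand side of the proposition. Finally, $\|G\,\psi(\sigma)\|=\|g\psi\|$ and $\|(G\circ\mathsf S_r)\,\psi(\sigma)\|=\|g\|\,\|\varphi\psi\|$. ∎

### 4.4 Loss of memory

**Proposition 4.8.** *There is an integer $L$, with $N^3T_1\le L\le K$, such that the following holds. If $\sigma$ is started from some $\mu_S^-$, then for all $x$ and all $t\ge L$,*
$$\mathbb P\Big(\sigma_t(x)\ne X_t^{-,t-L}(x),\ \sigma\text{ has no seed in }B(x,2\kappa L)\text{ during }[t-L,t]\Big)\le Ke^{-M\Gamma}.$$
*Moreover, $X$ has a seed at $0$ during $[0,2L]$ with probability at most $e^{-c_0\Gamma/3}$.*

**Proof:** In Steps 1–3 we work on a torus $\mathbb T$ of side $\lceil e^{c_0\Gamma/(100d)}\rceil$.

*Step 1: relaxation from the minus configuration.* Let $X^\pi$ be started from $\pi$. By (4.6) with $p=1$, its law stays within $e^{-c_0\Gamma/2}$ of $\pi$ up to time $|\mathbb T|$. Since $X\le X^\pi$, (2.1) and (4.6) give the last claim of the proposition.

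With Lemma 3.3, we also get $\mathbb P(X_t\in Z_x)\le2e^{-c_0\Gamma/2}$ for $N\le t\le|\mathbb T|$. Apply Proposition 4.7 with $p=1$ to the density of $X_t$, and use (2.3). The decreasing function $e(t)=\pi(\sigma_0)-\mathbb EX_t(0)$ then satisfies
$$e\le-Ke'+Ce^{-c_0\Gamma/3}.$$
So there is $T_2\in[N^d,K]$ such that
$$\mathbb P\big(X_t^\pi(x)\ne X_t(x)\big)\le e^{-c_0\Gamma/4}\qquad\text{for }T_2\le t\le|\mathbb T|.\tag{4.8}$$

Let $D_x(\eta)$ be the probability that the dynamics in $B(x,\kappa T_2)$ with minus boundary conditions, started from $\eta$ and from minus, differ at $x$ at time $T_2$. By (4.8), $\pi(D_x)\le2e^{-c_0\Gamma/4}$.

Apply Proposition 4.7 with $p=2$ and $\psi=\sqrt{D_x}$, square, and sum over $x$. We find $K_1\in[T_2,K]$ such that, for every $g$ vanishing on $\bigcup_{|y|\le r+K_1}Z_y$,
$$K_1^{-1}\sum_{x\in B(r)}\mu(g^2D_x)\le\mathcal E(g,g)+|\mathbb T|^{-1}\mu(g^2).\tag{4.9}$$

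*Step 2: an estimate for any initial configuration.* Let $\sigma=X^{\eta,0}$, with $\eta$ arbitrary. Let $n_t(r)$ be the number of sites of $B(r)$ where $\sigma_t\ne X_t$. Put $T_3=K_1N^{8d}$.

We claim that, for given $r$ and $s\in[T_2,K]$, the following holds with probability at least $1-e^{-c\Gamma}$. Either $\sigma$ visits some $Z_y$ with $y\in B(r)$ during $[s,s+T_3]$, or
$$\int_s^{s+T_3}\sum_{x\in B(r-3\kappa T_3)}D_x(\sigma_t)\,dt\le K_1N^d\big(1+n_s(r)+n_{s+T_3}(r)\big).\tag{4.10}$$

Let $\mathcal B=\{\rho_x\le\delta_0\text{ for all }x\}$. By (4.8), we may assume that at the times $s$ and $s+T_3$ we have $X=X^\pi\in\mathcal B$.

Start a process $\tilde\sigma$ at time $s$ from $\sigma_s$ on $B(r-\kappa T_3)$ and from $X^\pi_s$ elsewhere. It lies between $X$ and $\sigma$. Until time $s+T_3$, it equals $\sigma$ on $B(r-2\kappa T_3)$ and equals $X$ outside $B(r)$. So if the last factor in (4.10) equals $n$, then $\tilde\sigma$ differs from $X^\pi$ at no more than $n$ sites at both end times.

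Let $\mathcal B_n$ be the Hamming $n$-neighbourhood of $\mathcal B$. It satisfies $\mu(\mathcal B_n)\le(C|\mathbb T|)^n\mu(\mathcal B)$. The density of $\pi$, hence that of $X^\pi_s$, is at most $1/\mu(\mathcal B)$. So, on the event that $\tilde\sigma_s$ differs from $X^\pi_s$ at no more than $n$ sites, the density of $\tilde\sigma_s$ is at most $(C|\mathbb T|)^n/\mu(\mathcal B)$.

By (4.9), the killed Feynman–Kac semigroup with potential $K_1^{-1}\sum D_x$ has $L^2$ norm at most $e$ at time $T_3$. Hence (4.10) fails with this value of $n$ with probability at most
$$\frac{(C|\mathbb T|)^n}{\mu(\mathcal B)}\,\mu(\mathcal B_n)\,e^{1-N^dn}\le e^{-N^dn/2}.$$
Summing over $n\ge1$ proves the claim.

*Step 3: iteration.* Let $L_0=N^{2d}T_3$. For $1\le j\le N^d$, put
$$r_j=5\kappa L_0-3\kappa jT_3,\qquad I_j=[2jT_3,\ L_0-2jT_3],$$
$$V_j=\int_{I_j}n_t(r_j)\,dt,\qquad Y_j=\int_{I_{j+1}}\sum_{x\in B(r_{j+1})}D_x(\sigma_{t-T_2})\,dt.$$
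Suppose that $\sigma$ visits no $Z_y$ with $y\in B(5\kappa L_0)$ before time $L_0$.

Sum (4.10) over consecutive intervals in $I_j$, with a uniformly chosen offset. By Markov's inequality for the offset,
$$Y_j\le K_1N^{3d}(1+2V_j/T_3),$$
except with probability $2N^{-2d}$.

Next, $n_t(r_{j+1})$ is at most the number of sites of $B(r_{j+1})$ where $\sigma_t\ne X_t^{-,t-T_2}$. Given the past at time $t-T_2$, the mean of this number is the integrand of $Y_j$, up to $2|\mathbb T|e^{-T_2}$. Stopping the integrals when that of $Y_j$ reaches $2bN^{-4d}$, we get
$$\mathbb P(V_{j+1}\ge b,\ Y_j\le2bN^{-4d})\le3N^{-4d}\qquad\text{for }b\ge1.$$
There are at most $N^d$ relevant dyadic values of $b$. So $V_{j+1}\le2+N^{4d}Y_j$, except with probability $N^{-2d}$.

Together these bounds give $V_{j+1}\le\frac12V_j+2K_1N^{7d}$ for all $j$, except with probability $CN^{-d}$. Since $V_1\le K$, the last $V_j$ is smaller than $T_3$. So $n_t(4\kappa L_0)=0$ at some time $t\le L_0$. By finite speed of propagation, uniformly in $\eta$, and also on $\mathbb Z^d$,
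$$\mathbb P\Big(X^{\eta,0}_{L_0}\ne X_{L_0}\text{ somewhere in }B(\kappa L_0),\ \text{no visit to any }Z_y,\ |y|\le5\kappa L_0,\text{ before }L_0\Big)\le CN^{-d}.\tag{4.11}$$

*Step 4: amplification.* Let $n=\lceil N^d\rceil$. A disagreement between $\sigma$ and $X^{-,t-nL_0}$ at $(x,t)$ can be traced back to time $t-nL_0$. This gives a chain of $n$ adjacent cubes of side $\kappa L_0$, one for each time interval of length $L_0$.

By monotonicity, in each of these cubes $\sigma$ also differs from the process restarted from minus at the beginning of that interval. Suppose that $\sigma$ visits no $Z_y$ with $y\in B(x,2\kappa nL_0)$ after the first interval. By (4.11) and the Markov property, such a chain exists with probability at most $(CN^{-d})^{n-1}$.

For a process started from $\mu^-_S$, visits to $\mathcal X$ after the first interval have probability at most $Ke^{-M\Gamma}$, by admissibility and (2.1). By monotonicity, any integer $L\le K$ with $L\ge\max(nL_0,N^3T_1)$ is suitable. ∎

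## 5 Proof of the main results

### 5.1 Seed times and nuclei

Call $(x,s)\in\mathbb Z^d\times L\mathbb Z$ a *nucleus* if the dynamics in $B(x,3\kappa L)$, with minus boundary conditions and started from minus at time $s$, has a seed at $x$ during $[s,s+2L]$. Let $\varpi$ be the probability of this event.

Let $\sigma$ be started from $\mu_S^-$, where $S$ is empty or a half-space. Let $\tau(x)$ be the first time at which $\sigma$ has a seed at $x$. By convention, $\tau=0$ within distance $N^2$ of $S$.

With probability at least $1-e^{-M\Gamma/2}$, the following properties hold throughout any given region of radius and duration $e^{4C_1\Gamma}$. Here $t$ is a multiple of $L$, positive in (P2).

- **(P1)** No chain of clock rings covers a distance $\kappa L$ during $[t,t+L]$.
- **(P2)** If $\tau>t$ on $B(x,2\kappa L)$, then $\sigma_t(x)=X_t^{-,t-L}(x)$.
- **(P3)** If $t\ge\tau(x)+L$, then $\sigma_t$ has a seed at $x$ and $\sigma_t(x)=X_t^{+,t-L}(x)$.
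- **(P4)** $\tau(y)\le\tau(x)+L|x-y|$.
- **(P5)** If $\tau>t$ on $B(x,4\kappa L)$ and $(x,(t-L)_+)$ is not a nucleus, then $\tau(x)>t+L$.

Indeed, (P2) is Proposition 4.8. Properties (P3) and (P4) follow from Proposition 4.4, applied at the stopping times $\tau(x)$ and to the initial seeds in $S$. Property (P5) follows from (P1) and (P2).

By (P5), the process $X$ cannot have a seed at $0$ at time $e^{C_1\Gamma}$ unless a nucleus appeared earlier within distance $Ce^{C_1\Gamma}$. With the last claims of Propositions 4.4 and 4.8, this gives
$$e^{-(d+2)C_1\Gamma}\le\varpi\le e^{-c_0\Gamma/3}.\tag{5.1}$$

We now introduce the scales
$$T=L^{10},\qquad\gamma=T^{-1/5},\qquad t_0=\varpi^{-1/(d+1)},\qquad t_*=t_0T^4.$$
Since $\epsilon$ is small, the powers $T^C$ that appear below are all $o(t_0)$.

Nucleus events at space-time distance larger than $7\kappa L$ are independent. Call a nucleus a *leader* if it is lexicographically first among the nuclei within distance $7\kappa L$. Define $J$ so that $JL$ is the probability that a given point is a leader.

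A pair of nuclei at mutual distance in $(7\kappa L,50\kappa L]$ occurs near a given point with probability at most $L^C\varpi^2$. In the absence of such pairs, every nucleus is within distance $7\kappa L$ of a leader. Hence $c\varpi L^{-d-1}\le J\le\varpi$.

Moreover $t_*^{d+1}L^C\varpi^2\to0$. By the Chen–Stein method ([AGG], Theorem 2), the leaders in $B(2t_*)\times[0,2t_*]$ are asymptotically Poissonian in total variation. Spreading each point uniformly over its cell, we obtain a Poisson process $\Pi$ of intensity $J$ on $\mathbb R^d\times[0,\infty)$ such that, with probability tending to one:

> In $B(t_*)\times[0,t_*]$, each nucleus is within distance $CL$ of a point of $\Pi$, and conversely.

With probability tending to one, each cube of a partition of this region into cubes of side $t_0L^3$ receives a point before time $t_0$. A nucleus $(x,s)$ gives $\tau(x)\le s+2L$. So, for the process $X$ and for any velocity $v\ge c/L$,
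$$\tau\le t_0T\quad\text{and}\quad\Theta\le t_0T\qquad\text{on }\{|x|\le t_*\}.\tag{5.2}$$

### 5.2 The speed of a flat front

Let $n$ be a unit vector, and start $\sigma$ from $\mu^-_S$ with $S=\{x\cdot n\le0\}$. We use a martingale argument in the spirit of [Kes, AC].

**Lemma 5.1.** *For every $y$, the variable $\chi(y)=\tau(y)\wedge2T$ satisfies*
$$\mathbb P\big(|\chi(y)-\mathbb E\chi(y)|>T^{3/4}\big)\le T^C\varpi.$$

**Proof:** Let $E$ be the event that, in $B(y,CT)\times[0,3T]$, there is a nucleus or one of (P1)–(P5) fails. Then $\mathbb P(E)\le T^{d+2}\varpi$. Let $\mathcal F_t$ be the natural filtration.

For $t\in L\mathbb N$ with $t<2T$, let $\eta_t$ be plus within distance $11\kappa L$ of $\{\tau\le t\}$ and minus elsewhere. Outside $E$, two comparisons hold near $y$.

- At time $t+2L$, the process $X^{\eta_t,t+L}$ dominates $\sigma$. Indeed, it equals $X^{+,t+L}$ within distance $10\kappa L$ of $\{\tau\le t\}$. Elsewhere $\sigma=X^{-,t+L}$, by (P5) and (P2).
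- Let $s=t+12\kappa L^2$. At time $s+L$, the process $\sigma$ dominates $X^{\eta_t,s}$. Indeed, $\sigma=X^{+,s}$ within distance $12\kappa L$ of $\{\tau\le t\}$, by (P3) and (P4). Elsewhere $X^{\eta_t,s}=X^{-,s}$.

For each of these two restarted processes, consider the delay until it has a seed at $y$, counting only delays of at least $L$. On $\{\tau(y)>t\}\setminus E$, the difference $\tau(y)-t$ lies between the two delays, up to $CL^2$.

Given $\mathcal F_{t+L}$, the two delays have the same law, and this law is determined by $\eta_t$. So there is an $\mathcal F_t$-measurable variable $a_t$ such that
$$\big|\mathbb E[\chi(y)\mid\mathcal F_{t+L}]-a_t\big|\le CL^2+2T\,\mathbb P(E\mid\mathcal F_{t+L}).$$
For $t=0$, $a_t$ is deterministic.

Therefore $\chi(y)-\mathbb E\chi(y)$ is the sum of two terms. The first is a martingale with $2T/L$ increments bounded by $CL^2$. The second has $L^1$ norm at most $CT^2\mathbb P(E)$. We conclude with the inequalities of Azuma and Markov. ∎

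By translation invariance and monotonicity, $\mathbb E\chi(y)$ is a non-decreasing function of $y\cdot n$. Set
$$v^0(n)=T^{-1}\sup\{y\cdot n:\mathbb E\chi(y)\le T\}.$$
By (P4) and (P5), $c/L\le v^0\le C$. By Lemma 5.1, for each $y$, except with probability $T^C\varpi$,
$$\tau(y)\le T+T^{3/4}\ \text{ if }y\cdot n<v^0(n)T,\qquad\tau(y)\ge T-T^{3/4}\ \text{ if }y\cdot n>v^0(n)T.\tag{5.3}$$

Choose a net of mesh $1/T$ on the sphere. Define $v$ by interpolating the values of $v^0$ on this net with a partition of unity. Then $H$ is $CT$-Lipschitz. For each $n$, there are net points within distance $C/T$ of $n$ at which $v^0\ge v(n)$, and others at which $v^0\le v(n)$.

### 5.3 Proof of Theorem 1

From now on $\tau$ refers to the process $X$. Fix a large constant $C_2$.

For $z\in\mathbb Z^d$, $s\in L\mathbb N$ and $n$ in the net, start the half-space process for $\{(x-z)\cdot n\le0\}$ at time $s$. Use the common clocks and an independent initial sample. Call $(z,s)$ *regular* if, for all such $n$, this process satisfies the translated properties (P1)–(P5), together with (5.3) for all $y\in B(z,C_2T)$.

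Regularity is independent of the past at time $s$, and fails with probability at most $T^C\varpi$. The time $\tau_*(z)=\min_{B(z,2C_2T)}\tau$ is a stopping time, and $t_*^dT^C\varpi\to0$. So, with probability tending to one, all pairs with
$$|z|\le t_*\qquad\text{and}\qquad\tau_*(z)\le s\le\tau_*(z)+T^2$$
are regular. We work on this event, intersected with those of Section 5.1.

**Lemma 5.2.** *Let $|x|\le t_*/2$ and $q\in\mathbb R^d$.*

*i. If $\tau(y)\le\tau(x)+q\cdot(y-x)+1$ on $B(x,C_2T)$, then $H(q)\le1+\gamma$.*

*ii. If $\tau(y)\ge\tau(x)+q\cdot(y-x)-1$ on $B(x,C_2T)$, and there is no nucleus in $B(x,C_2T)\times[0,\tau(x)]$, then $H(q)\ge1-\gamma$.*

**Proof:** Let $n$ be the direction of $q$, arbitrary if $q=0$.

i. Suppose that $H(q)>1+\gamma$. Take a nearby net point $n'$ with $v^0(n')\ge v(n)$. Take $z=x-v(n)Tn'+O(1)$ with $(x-z)\cdot n'<v(n)T$.

At the sites of $B(x,C_2T)$ within distance $\kappa L$ of the half-space through $z$, we have $\tau\le\tau(x)-(1+\gamma)T+CL^2$. Let $s$ be the first multiple of $L$ above this bound. Then $\tau_*(z)\le s\le\tau(x)$, so $(z,s)$ is regular by (P4).

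By (P1) and (P3), $X$ dominates the half-space process in $B(x,C_2T)$ at time $s+L$. This domination persists near $x$ for a time $2T$. Then (5.3) gives
$$\tau(x)\le s+T+T^{3/4}+2L<\tau(x),$$
which is a contradiction.

ii. Suppose that $H(q)<1-\gamma$. Take a nearby net point $n'$ with $v^0(n')\le v(n)$. Take $z=x-v(n)Tn'+O(1)$ with $(x-z)\cdot n'>v(n)T$. Let $s$ be the last multiple of $L$ below $\tau(x)-(1-\gamma/2)T$.

Since there is no nucleus, iterating (P5) backwards in time shows that $s\ge\tau_*(z)$. So $(z,s)$ is regular, by (P4) again.

At the sites of $B(x,C_2T)$ within distance $2\kappa L$ of the complement of the half-space, we have $\tau\ge\tau(x)-(1-\gamma)T-CL^2>s+L$. By (P2) and (P3), the half-space process dominates $X$ in $B(x,C_2T/2)$ at time $s+L$. Then (5.3) gives
$$\tau(x)\ge s+T-T^{3/4}>\tau(x),$$
which is a contradiction. ∎

We compare $\tau$ with $\Theta$ by doubling the variables [CIL]. Fix a site $|x_0|\le t_0T^2$, and for $x\in\mathbb Z^d$ and $y\in\mathbb R^d$ put
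$$\Psi(x,y)=\frac{\|x-y\|_2^2}{2T^3}+\frac{(1+\|y-x_0\|_2^2)^{1/2}}{T^2}.$$
By (5.2), the two maxima considered below, taken over $|x|,|y|\le t_*$, are attained at points of norm at most $Ct_0T^3$.

First maximize $\tau(x)-(1+3\gamma)\Theta(y)-\Psi(x,y)$. At the maximum, Lemma 5.2 i applies with $q=(x-y)/T^3$. So $H(q)\le1+\gamma$ and $|x-y|\le CLT^3$.

The function $\Theta$ is touched from below at $y$ by a smooth function with gradient $(q+O(T^{-2}))/(1+3\gamma)$. At this gradient $H<1$, so $(y,\Theta(y))\in\Pi$. There is a nucleus near this point, and (P4) gives $\tau(x)\le\Theta(y)+CL^2T^3$. The maximum is thus at most $T^4$.

Next maximize $(1-3\gamma)\Theta(y)-\tau(x)-\Psi(x,y)$, and put $q=(y-x)/T^3$ at the maximum. The subsolution property gives $H(q)\le1-3\gamma+C/T<1-\gamma$. In particular $|x-y|\le CLT^3$.

By Lemma 5.2 ii, there is a nucleus in $B(x,C_2T)\times[0,\tau(x)]$. Hence $\Theta(y)\le\tau(x)+CL^2T^3$, and this maximum is also at most $T^4$.

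Evaluating both functions at $(x_0,x_0)$, we get
$$|\tau(x_0)-\Theta(x_0)|\le3\gamma\,\Theta(x_0)+2T^4.$$

Take $J_h=J$, $v_h=v$, $\gamma_h=3\gamma$ and $\ell_h=T^5$. Since $t_h\le Ct_0L^2$, part ii of the theorem follows from this estimate and (P1)–(P4). We use here that, by monotonicity, agreement with a process restarted from minus or plus implies agreement with any earlier restart of the same sign.

The constants in (5.1) do not depend on $\epsilon$, and $\ell_h\le e^{C\epsilon\Gamma}$. So we can let $\epsilon$ tend to zero slowly with $h$. This gives all the stated bounds.

For part i, comparison with the dynamics in fixed boxes shows that every limit point of the law of $X^{\pm,0}_{\ell_h}$ lies between $\mu_-$ and $\mu_+$. The law of $X^{+,0}_{\ell_h}$ dominates $\mu_+$, so it converges to $\mu_+$.

Since $\ell_h=e^{o(\Gamma)}$, Lemma 4.6 and Step 1 of Proposition 4.8 give $\mathbb E\rho_0(X_{\ell_h})\le\delta_0+o(1)$ for every small $\delta_0$. So every limit point of the law of $X_{\ell_h}$ has magnetization $-m^*$, and equals $\mu_-$. ∎

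### 5.4 Proof of Corollary 1.2

Let $G(t)=\mathbb P(\Theta(0)>t)$, and let $\|\cdot\|_{\mathcal K}$ be the gauge of $\mathcal K_h$. We have
$$\min_{(y,s)\in\Pi}\Big(s+\frac{\|x-y\|_2}{\max v_h}\Big)\le\Theta(x)\le\min_{(y,s)\in\Pi}\big(s+\|x-y\|_{\mathcal K}\big).$$
The first inequality holds because its left-hand side is a subsolution. The second holds because $z\cdot\nabla\Theta\le H(\nabla\Theta)\le1$ almost everywhere, for $z\in\mathcal K_h$. If $H$ is convex, it is the support function of $\mathcal K_h$, and the right-hand side is itself a subsolution. Hence
$$e^{-CJ_ht^{d+1}}\le G(t)\le e^{-(t/t_h)^{d+1}},$$
with equality on the right in the convex case.

The equation $H(\nabla\Theta)=1$ is invariant under dilations of space-time. So $G(st)$ is the probability that $\Theta(0)>t$ when the intensity is $s^{d+1}J_h$.

Let $a\ge b$ be integers with $a/b\le s^{d+1}$. Superpose $a$ independent Poisson processes of intensity $J_h/b$. If the decreasing event $\{\Theta(0)>t\}$ holds for their union, it holds for each of the $a$ unions of $b$ cyclically consecutive processes. Each process belongs to $b$ of these unions. The generalized Hölder inequality [Fin] then gives $G(st)\le G(t)^{a/b}$. Therefore
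$$G(st)\le G(t)^{s^{d+1}}\qquad\text{for }s\ge1.$$

It remains to pass from $G$ to $g_h$. Average the spins over $B(\ell_h^2)$. On this ball, $\Theta$ varies by at most $C\ell_h^3$, which is $o(\Theta(0))$ in probability. By finite speed of propagation and Theorem 1 i, the averages of $X_t^{\pm,t-\ell_h}$ tend to $\pm m^*$ in probability. The average of $X_t$ lies between them.

Theorem 1 ii thus gives, for some $\gamma_h'\to0$ and uniformly in $\ell_h\le t\le At_h$,
$$G\big((1+\gamma'_h)t\big)-o(1)\le g_h(t)\le G\big((1-\gamma'_h)t\big)+o(1).$$
Since $g_h$ is non-increasing and $A$ is arbitrary, (1.1) and (1.2) follow.

Finally, $g_h(\ell_h)\to1$, so a time scale $t'_h$ as in the corollary would exceed $\ell_h$. Then (1.2) with $s=2$ would give $e^{-2}\le e^{-2^{d+1}}$, which is false. ∎
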